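# Efficient allocation between two gross substitutes bidders needs many rounds of interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** When bidders regard goods as substitutes, an efficient allocation can be found with polynomial communication, although the valuations themselves may be exponentially long. Dobzinski, Nisan and Oren showed that one round of messages does not suffice. One might still hope that a few rounds, or polylogarithmically many, would do. We show that they do not, even for two bidders. With $m$ items and messages of polynomial length, every randomized protocol that finds an efficient allocation needs $m^{\Omega(1/\log\log m)}$ rounds. The same bound holds for weighted matroid intersection when each party holds one matroid. The proof encodes pointer chasing in a network of matroids. A direct encoding loses a constant factor of capacity at every step, and our main tool is a construction that undoes this loss.

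## 1 Introduction

Markets reach good allocations through conversation. Prices are announced, bidders respond, and the process repeats. Each repetition takes time, so it matters how many are really needed.

Gross substitutes valuations are the natural setting for this question. For them, an exactly efficient allocation can be found with polynomial communication (Nisan and Segal, 2006), whereas a single round of simultaneous messages requires exponential communication (Dobzinski et al., 2014). These results leave the number of rounds undetermined. We are not aware of an earlier bound that excludes even two rounds.

Our goal is to decide whether modest interaction suffices. *We prove that it does not: with two bidders and polynomial communication, the number of rounds must exceed every power of $\log m$.*

Section 2 states the results and sets up our networks. Section 3 builds the basic components, and Section 4 gives the construction that restores lost capacity. Section 5 derives the lower bounds. The longer proofs are in the appendices.

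### 1.1 Existing Evidence of the Problem

Dobzinski et al. (2014) asked for lower bounds beyond one round, phrasing the question in terms of approximation ratios. Alon et al. (2015) gave such a bound for unit-demand bidders with short messages. Assadi (2017) showed that many subadditive bidders need $\Omega(\log m/\log\log m)$ rounds to achieve a constant approximation. For exact matching, Guruswami and Onak (2013) proved a nearly logarithmic bound on streaming passes.

None of these applies here. Unit-demand valuations and graphs fit into one message of polynomial length, and subadditive valuations need not be substitutes.

Chakrabarty et al. (2021) proved that matroid intersection needs polynomially many rounds of *rank queries*. Their hard matroids are determined by a hidden partition, which a party that knows it can simply announce. Our bound allows arbitrary messages.

## 2 Proposed Approach

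Alice and Bob hold valuations $v_A,v_B$ on a set $E$ of $m$ items. An allocation $(S,E\setminus S)$ is *efficient* if it maximizes $v_A(S)+v_B(E\setminus S)$. In each round both bidders simultaneously send a message, which may depend on their own valuation, earlier messages and public randomness. The output is a function of the messages and the randomness. Computation is unrestricted, and logarithms are binary.

A *weighted matroid rank valuation* assigns to $S$ the largest weight of an independent subset of $S$, for a given matroid and nonnegative item weights. These valuations are gross substitutes (see Paes Leme, 2017).

**Theorem 1 (Weighted Valuations).** *There is an absolute constant $c>0$ with the following property. Let $m\ge16$ and let $b\ge\log m$ be an integer. Suppose a protocol with $2^b$-bit messages finds an efficient allocation with probability at least $2/3$ for every pair of weighted matroid rank valuations. Then it uses at least*
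$$\left\lfloor \tfrac14\, m^{c/\log b}\right\rfloor$$
*rounds. This holds even if the weights are publicly known integers of $O(m)$ bits.*

Messages of polynomial or quasi-polynomial length therefore require $m^{\Omega(1/\log\log m)}$ rounds. Without weights we obtain a smaller bound.

**Theorem 2 (Unweighted Valuations).** *In the same setting, a protocol that is only required to succeed for unweighted matroid rank valuations uses at least $\lfloor\log_8(m/(144b))\rfloor$ rounds.*

We describe the hard instances as flow problems.

**Definition 1 (Network).** A *network* is a directed multigraph without loops, with integer arc costs and, at each node, a matroid on the incident arcs. It may have *input arcs* without a tail and *output arcs* without a head. Given a $0/1$ vector $x$ on the arcs, a node *receives* its entering arcs with $x_e=1$ and its leaving arcs with $x_e=0$. We call $x$ a *flow* if every node receives a base of its matroid.

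In every flow, outflow minus inflow at a node equals its out-degree minus its rank. We call this number its *supply*. If the matroid is uniform, the supply equation is the only constraint at the node, and we call the node *ordinary*.

Fix $K=48b$ and $N=2^{K/8}$. Choose words $a^1,\dots,a^N\in\{0,1\}^K$, each with $K/2$ ones, at pairwise Hamming distance at least $K/4$. A greedy choice succeeds. There are at least $2^K/(K+1)$ balanced words, each choice excludes at most $2^{0.82K}$ of them, and $K\ge192$.

Input and output arcs will have *types* $k\in[K]$. A set of typed arcs *carries* $\omega\in[N]$ if each of its arcs of type $k$ has flow $a^\omega_k$, for all $k$.

**Definition 2 (Relay).** An $(\alpha,\beta)$-*relay* for $f:[N]\to[N]$ is a network with $\alpha$ input arcs and $\beta$ output arcs of each type such that, for every $\omega$:

1. some flow has inputs carrying $\omega$;
2. in every cheapest such flow, the outputs carry $f(\omega)$.

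Its *loss* is $\alpha/\beta$.

### 2.1 Motivation for Using Relays

**Why a direct chain is not enough.** A single node can relay any function with constant loss. Chaining nodes that belong alternately to Alice and Bob encodes pointer chasing. Losses multiply along the chain, however, so $m$ items support only $O(\log m)$ steps.

**Why the loss can be undone.** We build a network that carries a signal of size $r$ on many bundles of arcs. The signals nearly cancel at every node, so steering them takes only $O(1)$ outside flow per bundle. They can then drive many copies of a lossy relay. Collecting the outputs of these copies takes a further $O(\log r)$ outside flow per unit. A loss of order $r$ is thus replaced by a loss of order $\log r$.

## 3 Basic Relays

Our first component stores an arbitrary table. That a matroid can hide superpolynomially much data was shown by Balcan and Harvey (2011). We use the split matroids of Joswig and Schröter (2017), in the hypergraph form of Bérczi et al. (2023).

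**Lemma 1 (Table Node).** *Consider a node with entering arcs $P$ and leaving arcs $Q$. Let $U_1,\dots,U_N\subseteq P$ have a common size, and let $V_1,\dots,V_N\subseteq Q$ have a common size. Suppose $|U_\omega\setminus U_{\omega'}|\ge|Q|$ whenever $\omega\ne\omega'$. Then there is a matroid on $P\cup Q$ with the following property. If the entering arcs with flow one are exactly $U_\omega$, the node receives a base if and only if the leaving arcs with flow one are exactly $V_\omega$.*

*Proof.* See Appendix A. ∎

Take $\alpha$ input arcs and one output arc of each type. Then $|Q|=K$, and distinct codewords give $|U_\omega\setminus U_{\omega'}|\ge\alpha K/8$. Hence, for every $\alpha\ge8$ and every $f$, a single table node with zero costs is an $(\alpha,1)$-relay for $f$.

**Lemma 2 (Composition).** *Let $w$ be a positive integer. From $(w\beta,\beta)$-relays for $f$ and $g$, one obtains a $(w^2\beta,\beta)$-relay for $g\circ f$ using $w$ copies of the first and one copy of the second.*

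*Proof.* Identify the outputs of the $w$ copies with the inputs of the second relay, type by type. Multiply the costs in the copies by one plus the total absolute cost of the second relay.

Suppose the inputs carry $\omega$. Cheapest flows in the copies deliver $f(\omega)$, so they extend to a flow of the whole network. By the scaling, every cheapest flow of the whole network is therefore cheapest in each copy. Its restriction to the second relay is then a cheapest flow with input $f(\omega)$. ∎

## 4 Relays of Constant Loss

Fix the absolute constants
$$w=2^{11},\qquad r=w^2/2,\qquad D=r^2,\qquad \ell=47,$$
and let $Z=DK^{D-1}$.

**Theorem 3 (Restoring the Loss).** *From a $(w^2\beta,\beta)$-relay for $f$ with $n$ arcs, one can build a $(w\beta',\beta')$-relay for $f$ with $O(K^Dn)$ arcs, where $\beta'=Z\beta/2$. It consists of $Z$ copies of the given relay and additional parts. Those parts, including their matroids, depend only on the code, on $\beta$ and on the costs of the given relay.*

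### 4.1 The Construction

Write $\alpha=w^2\beta=2r\beta$. Some new arcs have a *toll*, which is converted to a cost at the end.

- **Tuples.** There is a node for every $t\in[K]^D$.
- **Sites.** A *site* is a tuple with one coordinate left blank, so there are $Z$ sites. Let $s[k]$ be the tuple obtained by writing $k$ in the blank of $s$. Each site has a copy of the given relay, $K$ *port* nodes, $K$ *exit* nodes and one *drain* node. The copy's inputs of type $k$ leave port $k$, and its outputs of type $k$ enter exit $k$.
- **Bundles.** There are $\alpha$ parallel arcs from $s[k]$ to port $k$ of $s$. For each $i=-r+1,\dots,r$, exactly $\beta$ of them have toll $2i-1$.
- **Spill arcs.** Each port has $\alpha$ arcs to its drain and $\alpha$ arcs from it. Each exit has $\beta$ arcs to its drain.
- **Collectors.** There are $K$ collector nodes. The $\beta'$ new output arcs of type $k$ leave collector $k$.
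- **Lines.** From exit $k$ of every site, $\beta$ separate *lines* lead to collector $k$. A line has nodes $u_0,\dots,u_\ell$, one arc from the exit to $u_0$, and one arc from $u_\ell$ to the collector. For $i=1,\dots,\ell$, its $i$th *switch* consists of two arcs from $u_{i-1}$ to $u_i$, with tolls $0$ and $2^{i-1}$.
- **Control.** The new input arcs, $w\beta'$ of each type, all enter one table node. Its leaving arcs, called *control arcs*, are distributed as in Table 1. Its table is specified in Appendix B.

All other new nodes are ordinary, with the supplies in Table 1.

| Node | Number of nodes | Supply | Control arcs entering each |
|---|---|---|---|
| Tuple | $K^D$ | $\beta D(r-5)$ | $10\beta D$ |
| Drain | $Z$ | $-\beta K$ | $\beta K$ |
| Line node | $(\ell+1)\beta KZ$ | $-1$ | $2$ |
| Port, exit or collector | $2KZ+K$ | $0$ | $0$ |

*Table 1: Supplies and control arcs.*

Since $DK^D=KZ$, the number of control arcs is
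$$(10+1+96)\,\beta KZ=214\,\beta'K\le w\beta'K/8. \tag{1}$$
This is the inequality that Lemma 1 requires.

The copies keep their costs. Each spill arc costs $\Lambda_1$, defined as one plus the total absolute cost of all copies. Let $\Lambda_2$ be one plus the total absolute cost of all copies and spill arcs. An arc with toll $\tau$ costs $\Lambda_2\tau$, and the remaining new arcs cost zero. A cheapest flow therefore minimizes first the total toll, then the number of spill arcs used, and then the cost inside the copies.

The control node adjusts the supplies so that the bundles deliver $\omega$ to at least half of the sites. It also sets the switches so that the total toll does not depend on which lines these sites use. The copies at those sites are then free to choose their own outputs. Appendix B proves Theorem 3 along these lines.

## 5 Round Lower Bounds

In *pointer chasing*, there are functions $f_1,\dots,f_T:[N]\to[N]$. Alice holds those of odd index and Bob those of even index. Let $\omega_0=1$ and $\omega_t=f_t(\omega_{t-1})$. The task is to find $\omega_T$. The next lemma is a version of the bound of Nisan and Wigderson (1993) for our model.

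**Lemma 3 (Pointer Chasing).** *If the $f_t$ are independent and uniform, a protocol with at most $T-1$ rounds and $C$-bit messages outputs $\omega_T$ with probability at most*
$$\frac1N+T\sqrt{\frac{T(2C+\log N)}{N}}.$$

*Proof.* See Appendix C. ∎

For $C=2^b$, $N=2^{6b}$ and $T\le 2^b$, this is at most $2^{-6b}+2^{3/2-b}$, which is below $1/4$ because $b\ge4$.

### 5.1 From Relays to Auctions

**Lemma 4 (Reduction).** *Suppose that for every $f_1,\dots,f_T$ there is a relay for $f_T\circ\dots\circ f_1$, on a fixed graph with $n$ arcs and fixed costs. Suppose each node has a fixed owner, Alice or Bob, who can determine its matroid. Then each party can form a weighted matroid rank valuation on at most $2n$ items such that every efficient allocation reveals $\omega_T$. If all costs are zero, unweighted rank valuations suffice.*

*Proof.* Give each input arc of type $k$ its own ordinary tail with supply $a^1_k$. Let all output arcs enter one ordinary sink with supply $-\beta K/2$. The sink imposes no further restriction, because the supply equations already fix the total output. Give the new nodes to Alice.

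Subdivide every arc whose ends have the same owner by an ordinary node of supply zero belonging to the other party, and keep the cost on one half. The resulting arcs form the item set $E$. Each item has one end at a node of Alice and one at a node of Bob.

Let $M_A$ and $M_B$ be the direct sums of the matroids at their respective nodes. Flows correspond exactly to allocations $(S,E\setminus S)$ in which $S$ is a base of $M_A$ and $E\setminus S$ is a base of $M_B$. Since a flow exists, the two ranks add up to $|E|$.

Put $g_e=-\mathrm{cost}(e)$ if Alice owns the head of $e$, and $g_e=\mathrm{cost}(e)$ otherwise. The cost of a flow is then a constant minus $g(S)=\sum_{e\in S}g_e$. Let $\Lambda=1+\sum_e|g_e|$. Give Alice the matroid $M_A$ with weights $2\Lambda+g_e$, and give Bob the matroid $M_B$ with all weights $2\Lambda$.

An allocation that corresponds to a flow has welfare $2\Lambda|E|+g(S)>2\Lambda|E|-\Lambda$. In any other allocation one of the two bundles is dependent, so the welfare is less than $2\Lambda(|E|-1)+\Lambda$. Efficient allocations are therefore exactly the cheapest flows, and their outputs carry $\omega_T$. When all costs vanish, all weights are equal. ∎

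We can increase the number of items to $m$ by adding loops to both matroids.

### 5.2 Proof of Theorem 1

At level $0$, relay each $f_t$ by a single table node with parameters $(w,1)$. At level $j+1$, compose two level-$j$ relays by Lemma 2 and then apply Theorem 3. By induction, a level-$j$ relay has loss $w$ and computes a composition of $2^j$ consecutive functions.

Its graph and costs do not depend on the functions. The only matroids that do are those of the level-$0$ nodes. We assign each of these nodes to the holder of its function and all other nodes to Alice, so Lemma 4 applies.

Let $n_j$ be the number of arcs at level $j$. We have $n_0=(w+1)K$ and $2n_j\le n_{j+1}=O(K^Dn_j)$. Hence, for an absolute constant $\gamma$,
$$2^jK\le n_j\qquad\text{and}\qquad 2n_j\le K^{\gamma(j+1)}.$$

Let $\xi=\log m/(\gamma\log K)$ and $c=1/(4\gamma)$. Since $\log K\le4\log b$, we have $2^\xi\ge m^{c/\log b}$. If $\xi<1$, the claimed bound is zero. Otherwise take $j=\lfloor\xi\rfloor-1$ and $T=2^j$. Then $2n_j\le m$, $T\le m\le2^b$ and $T>\frac14m^{c/\log b}$. By Lemmas 3 and 4, a protocol with fewer than $T$ rounds succeeds with probability below $1/4$ on random functions, which is a contradiction.

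It remains to bound the weights. Let $L_j$ be the logarithm of one plus the total absolute cost at level $j$. The scalings in Lemma 2 and Section 4.1 give
$$L_{j+1}\le2L_j+O(\log n_{j+1})=2L_j+O((j+2)\log K).$$
Thus $L_j=O(2^j\log K)=O(m)$. ∎

### 5.3 Proof of Theorem 2

Let $T=\lfloor\log_8(m/(144b))\rfloor$, and assume $T\ge1$. For $t=1,\dots,T$, let stage $t$ consist of $8^{T-t}$ table nodes, each an $(8,1)$-relay for $f_t$. Identify the outputs of each stage with the inputs of the next, and set all costs to zero.

By Lemma 1, an input codeword forces the entire flow, so this network is a relay for $f_T\circ\dots\circ f_1$. It has at most $\frac87K8^T\le m/2$ arcs. Lemmas 3 and 4 complete the proof. ∎

## 6 Conclusion

Polynomial communication suffices to allocate substitutes efficiently, but it cannot be compressed into polylogarithmically many rounds. Three consequences are immediate.

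- **Matroid intersection.** Our flows are the common bases of $M_A$ and the dual of $M_B$. Theorem 1 therefore holds for two-party weighted matroid intersection with public weights.
- **Equilibria.** It holds for finding a Walrasian equilibrium, because an equilibrium allocation is efficient.
- **Demand queries.** It holds for algorithms that ask polynomially many value or demand queries per round, because the answers fit in one message.

We do not determine the exact number of rounds. The augmenting path algorithm solves weighted matroid intersection in $O(m)$ rounds of polynomial communication, and a lower bound of $m^{\Omega(1)}$ remains open. Theorem 1 also concerns exact efficiency, uses large weights and has a very small constant $c$. For small weights we prove only the logarithmic bound of Theorem 2.

## References

N. Alon, N. Nisan, R. Raz and O. Weinstein. Welfare maximization with limited interaction. *FOCS*, 2015. arXiv:1504.01780.

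S. Assadi. Combinatorial auctions do need modest interaction. *EC*, 2017. arXiv:1705.01644.

M.-F. Balcan and N. Harvey. Learning submodular functions. *STOC*, 2011.

K. Bérczi, T. Király, T. Schwarcz, Y. Yamaguchi and Y. Yokoi. Hypergraph characterization of split matroids. *Journal of Combinatorial Theory, Series A*, 2023. arXiv:2202.04371.

D. Chakrabarty, Y. Chen and S. Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization and matroid intersection. arXiv:2111.07474, 2021.

S. Dobzinski, N. Nisan and S. Oren. Economic efficiency requires interaction. *STOC*, 2014. arXiv:1311.4721.

V. Guruswami and K. Onak. Superlinear lower bounds for multipass graph processing. *CCC*, 2013. arXiv:1212.6925.

M. Joswig and B. Schröter. Matroids from hypersimplex splits. *Journal of Combinatorial Theory, Series A*, 2017.

N. Nisan and I. Segal. The communication requirements of efficient allocations and supporting prices. *Journal of Economic Theory*, 2006.

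N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM Journal on Computing*, 1993.

R. Paes Leme. Gross substitutability: An algorithmic survey. *Games and Economic Behavior*, 2017.

# Appendices

## Appendix A: Proof of Lemma 1

Let $u=|U_\omega|$, $v=|V_\omega|$, $q=|Q|$ and $\rho=u+q-v$. Put $H_\omega=U_\omega\cup V_\omega$. Call $I\subseteq P\cup Q$ independent if $|I|\le\rho$ and $|I\cap H_\omega|\le u$ for all $\omega$. For $\omega\ne\omega'$,
$$|H_\omega\cap H_{\omega'}|\le(u-q)+v=2u-\rho. \tag{2}$$

To check the exchange axiom, let $I,J$ be independent with $|I|<|J|$. At most one $\omega$ has $|I\cap H_\omega|=u$, since two would give $|I|\ge\rho$ by (2). If there is none, any element of $J\setminus I$ can be added to $I$. If there is one, then
$$|J\setminus H_\omega|\ge|J|-u>|I\setminus H_\omega|,$$
and any element of $J\setminus(H_\omega\cup I)$ can be added. So we have a matroid.

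The set $B_\omega=U_\omega\cup(Q\setminus V_\omega)$ has $\rho$ elements. It meets $H_\omega$ in $u$ elements, and every other $H_{\omega'}$ in at most $(u-q)+q$ elements. Hence it is a base. Conversely, a base $B$ with $B\cap P=U_\omega$ must avoid $V_\omega$, and counting gives $B=B_\omega$. Since the node receives the leaving arcs of flow zero, this is the assertion. ∎

## Appendix B: Proof of Theorem 3

The construction adds $O(\beta KZ)$ arcs to the copies. Since $\beta K\le n$, the size bound holds.

For each $\omega$ we now describe a reference flow and use it to define the control table. We then show that every cheapest flow has the same output as the reference flow.

### B.1 Heights

Fix $\omega$ and put $\sigma_k=2a^\omega_k-1$. The *height* $h$ of a tuple or site is the sum of $\sigma_k$ over its nonblank entries $k$. Thus $h(s[k])=h(s)+\sigma_k$. For integers $i$, define
$$\psi(i)=\min\{r,\max\{0,4r-|i|\}\},\qquad \varphi(i)=\sum_{i'<i}\psi(i').$$
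The function $\psi$ changes by at most one between consecutive integers. It equals $r$ for $|i|\le3r$ and vanishes for $|i|\ge4r$. Also $0\le\varphi<8r^2$.

The *drop* of the bundle $(s,k)$ is
$$\delta(s,k)=\varphi(h(s[k]))-\varphi(h(s))=\begin{cases}\psi(h(s))&\text{if }\sigma_k=1,\\-\psi(h(s)-1)&\text{if }\sigma_k=-1.\end{cases}$$
It is an integer in $[-r,r]$.

**Claim 1.**

1. *At least half of the sites have $\delta(s,k)=r\sigma_k$ for all $k$.*
2. *Every site has $|\sum_k\delta(s,k)|\le K/2$.*
3. *The drops of the $D$ bundles leaving any tuple have a sum of absolute value at most $5D$.*

*Proof.* The word $a^\omega$ is balanced, so the height of a uniformly random site is a sum of $D-1$ independent uniform signs. By Chebyshev's inequality, at least three quarters of the sites have $|h(s)|\le2r$. These sites satisfy part 1.

Balance also gives $\sum_k\delta(s,k)=\frac K2\big(\psi(h(s))-\psi(h(s)-1)\big)$, which proves part 2.

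A tuple of height $h$ has $(D+h)/2$ entries of sign $+1$ and $(D-h)/2$ of sign $-1$. Its drops therefore sum to
$$\frac{D+h}{2}\psi(h-1)-\frac{D-h}{2}\psi(h)=\frac D2\big(\psi(h-1)-\psi(h)\big)+\frac h2\big(\psi(h-1)+\psi(h)\big).$$
This vanishes unless $|h|\le4r$, and then its absolute value is at most $D/2+4r^2\le5D$. ∎

Choose exactly $Z/2$ sites satisfying part 1, by a rule that depends only on $\omega$. Call them *active* and the others *idle*. Give each tuple and site the potential $p=2\varphi(h)$, and give each site the price
$$\pi_s=\begin{cases}p(s)&\text{if $s$ is active},\\ p(s)+1&\text{if $s$ is idle}.\end{cases}$$
Since $0\le\pi_s\le16r^2=2^{46}$, we can write $\pi_s=\sum_{i=1}^{\ell}2^{i-1}z_{s,i}$ with bits $z_{s,i}$. Set $z_{s,0}=z_{s,\ell+1}=0$.

### B.2 The Reference Flow and the Control Table

Define $x^\omega$ on all arcs except the new inputs and the control arcs as follows.

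- Every copy runs a cheapest flow with input $\omega$, and so has output $f(\omega)$.
- Bundle $(s,k)$ uses the arcs of toll below $2\delta(s,k)$. There are $\beta(r+\delta(s,k))$ of them.
- At an active site, port $k$ thus gets $\alpha a^\omega_k$ units, which is exactly what its copy takes. No spill arc is used. Each line from exit $k$ has flow $y=a_k^{f(\omega)}$ on its first and last arc.
- At an idle site, all lines have $y=0$. Spill arcs balance the ports and take the copy's output to the drain. There are enough of them, since the imbalance at a port is at most $\alpha$.
- Switch $i$ of a line from $s$ carries $y+z_{s,i}$ units, using the arc of toll zero first.
- Collector $k$ gets $\beta' a_k^{f(\omega)}$ units and passes them to its outputs, which therefore carry $f(\omega)$.

Let $d_v(\omega)$ be outflow minus inflow at a new ordinary node $v$, not counting control arcs. It is zero at ports, exits and collectors. At the other nodes:

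- At a tuple, it lies in $[\beta D(r-5),\beta D(r+5)]$ by Claim 1(3).
- At the node $u_i$ of a line from $s$, it equals $z_{s,i+1}-z_{s,i}\in[-1,1]$.
- At an active drain, it is zero. An idle drain has net inflow
$$\beta\sum_k\big(r+\delta(s,k)\big)-\frac{\alpha K}2+\frac{\beta K}2=\beta\sum_k\delta(s,k)+\frac{\beta K}{2},$$
so $d_v(\omega)\in[-\beta K,0]$ by Claim 1(2).

None of these numbers depends on $f$. By Table 1, $d_v(\omega)-\mathrm{supply}(v)$ lies between zero and the number of control arcs entering $v$. Let $V_\omega$ contain that many of those arcs, for each $v$.

The sum $\sum_vd_v(\omega)$ equals the total output $\beta'K/2$ minus the total supply inside the copies. It does not depend on $\omega$, so the sets $V_\omega$ have a common size.

Let $U_\omega$ be the set of new input arcs of those types $k$ with $a^\omega_k=1$. Then $|U_\omega\setminus U_{\omega'}|\ge w\beta'K/8$ for $\omega\ne\omega'$. By (1), Lemma 1 applies, and we use its matroid at the control node. Putting flow on $U_\omega$ and $V_\omega$ makes $x^\omega$ a flow of the whole network. This proves the first property of a relay.

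### B.3 Cheapest Flows

Let $x$ be any flow whose inputs carry $\omega$. By Lemma 1, it agrees with $x^\omega$ on the control arcs. If a line $L$ from $s$ has flow $y_L$ on its first arc, the supply equations force $y_L+z_{s,i}$ units through switch $i$ and $y_L$ units through its last arc. The toll of the line is therefore at least
$$\sum_i2^{i-1}z_{s,i}\,y_L=\pi_sy_L,$$
with equality exactly when its switches use the arcs of toll zero first.

**Claim 2.** *Such a flow $x$ has minimum total toll if and only if it agrees with $x^\omega$ on all bundles, has $y_L=0$ on all lines from idle sites, and uses the arc of toll zero first in every switch.*

*Proof.* Let $\delta_e$ be the drop of the bundle containing $e$, and consider
$$\Phi=\sum_{\text{bundle arcs }e}2\delta_e\,x_e+\sum_s\ \sum_{L\text{ from }s}p(s)\,y_L.$$
Since $2\delta(s,k)=p(s[k])-p(s)$,
$$\Phi=\sum_tp(t)\,(\text{bundle flow out of }t)+\sum_sp(s)\,(\text{line flow out of }s-\text{bundle flow into }s).$$
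The first factor in parentheses is fixed by the supply equation at $t$. The second is fixed by the sum of the supply equations over the ports, exits, drain and copy of $s$. Hence $\Phi$ is the same for all flows with input $\omega$. Moreover,
$$\text{total toll}\ \ge\ \Phi+\sum_{\text{bundle arcs }e}\big(\mathrm{toll}(e)-2\delta_e\big)x_e+\sum_{s\text{ idle}}\ \sum_{L\text{ from }s}y_L,$$
with equality exactly under the condition on switches.

Every coefficient $\mathrm{toll}(e)-2\delta_e$ is odd and hence nonzero. The reference flow attains equality and minimizes each term on the right separately. The claim follows. ∎

**Claim 3.** *In every cheapest flow $x$ with input $\omega$, the outputs carry $f(\omega)$.*

*Proof.* The flow $x$ minimizes the toll, so it satisfies the conditions of Claim 2. Fix an active site $s$. Replace $x$ by $x^\omega$ on the copy, the spill arcs and the lines of $s$.

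The bundles and control arcs already agree with $x^\omega$, so all constraints still hold, except possibly at the collectors. Only lines from active sites deliver flow, so each collector gets at most $\beta Z/2=\beta'$ units. We can therefore rebalance the collectors on their output arcs at no cost. The result is a flow, and its toll is minimum by Claim 2.

If $x$ used a spill arc at $s$, the replacement would use fewer spill arcs and be cheaper. So $x$ uses none, and the inputs of the copy at $s$ carry $\omega$. If $x$ were not a cheapest flow of that copy for this input, the replacement would again be cheaper. Hence the outputs of the copy carry $f(\omega)$, and all of this flow enters the lines.

This holds at each of the $Z/2$ active sites. Collector $k$ therefore gets exactly $\beta' a_k^{f(\omega)}$ units, so each of its $\beta'$ output arcs has flow $a_k^{f(\omega)}$. ∎

This proves the second property of a relay, and with it Theorem 3. ∎

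## Appendix C: Proof of Lemma 3

By averaging and padding, assume the protocol is deterministic and has exactly $T-1$ rounds. Let $H_t$ consist of the messages of the first $t$ rounds together with $\omega_1,\dots,\omega_t$. Each value of $H_t$ is specified by conditions that involve one party's input at a time. The two inputs are therefore independent given $H_t$.

Let $\varepsilon_t$ be the expected total variation distance between the law of $\omega_{t+1}$ given $H_t$ and the uniform law. Clearly $\varepsilon_0=0$.

Fix $t\le T-2$, and let $Y$ be the message sent in round $t+1$ by the holder of $f_{t+2}$. For $i\in[N]$, let $\Delta_i$ be the total variation distance between the law of $f_{t+2}(i)$ given $(H_t,Y)$ and the uniform law.

Given $H_t$, both $\omega_{t+1}$ and the other message of round $t+1$ are functions of the other party's input. They are thus independent of $(f_{t+2},Y)$ given $H_t$. Since $0\le\Delta_i\le1$,
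$$\varepsilon_{t+1}=\mathbb E\,\Delta_{\omega_{t+1}}\le\varepsilon_t+\frac1N\sum_{i=1}^N\mathbb E\,\Delta_i.$$

The values $f_{t+2}(i)$ are independent and uniform. Pinsker's inequality, Jensen's inequality and superadditivity of mutual information give
$$\frac1N\sum_{i=1}^N\mathbb E\,\Delta_i\le\sqrt{\frac{I(f_{t+2};H_t,Y)}{N}}\le\sqrt{\frac{T(2C+\log N)}{N}},$$
where the last step bounds the entropy of $(H_t,Y)$ by its length.

Summing over $t$ bounds $\varepsilon_{T-1}$. The output is a function of $H_{T-1}$, so it equals $\omega_T$ with probability at most $1/N+\varepsilon_{T-1}$. ∎
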